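# Spanning trees and the Bragg glass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground state of the discrete Gaussian model on a disordered substrate in $\mathbb Z^3$ has a scaling limit. The limit is invariant under translations, rotations and dilations, and its covariance is logarithmic. It is not Gaussian: its averages against test functions have tails at most $Ce^{-ct^3}$. This constructs, for this model, the Bragg glass fixed point predicted for pinned elastic media in three dimensions.

The proof couples the ground state to a uniform spanning tree. The limit field is an explicit function of the continuum tree and of one coin toss at each branch point. It is a three-dimensional counterpart of the winding field of a planar spanning tree.

## 1. Introduction

### 1.1 Main results

Let $\Lambda\subset\mathbb Z^3$ be finite and let $(\omega_x)$ be independent and uniform on $[0,1)$. Consider the functions $u$ which vanish outside $\Lambda$ and satisfy $u(x)\in\omega_x+\mathbb Z$ for $x\in\Lambda$. Almost surely exactly one of them minimises
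$$\mathcal E(u)=\sum_{\text{edges }xy}(u(x)-u(y))^2 .$$
We call it the **ground state** $u^\Lambda$. This is the random-phase sine-Gordon model at infinite coupling and zero temperature. It is a basic model of a periodic elastic medium, such as a charge density wave, pinned by impurities. In three dimensions such media are predicted to form a **Bragg glass**, whose displacement field is scale invariant, logarithmically correlated and non-Gaussian.

For $\Lambda=[-L,L]^3$ and $L\to\infty$, the field $u^\Lambda-u^\Lambda(0)$ converges in law to a field $u$ with stationary increments (Proposition 6.1). Set $u^\delta(x)=u(\lfloor x/\delta\rfloor)$ for $x\in\mathbb R^3$. A *test function* is an element of $C_c^\infty(\mathbb R^3)$ with integral zero.

**Theorem 1.1.** *As $\delta\to0$, $u^\delta$ converges in law to a random distribution $\mathfrak h$, in $H^{-\eta}_{\rm loc}(\mathbb R^3)$ modulo constants, for every $\eta>0$. Moreover:*

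1. *The law of $\mathfrak h$ is invariant under translations, rotations and dilations.*
2. *The field $\mathfrak h$ is centred, and there is $\mathsf A\in(0,\infty)$ such that for every test function $\varphi$,*
$$\mathbb E\,\mathfrak h(\varphi)^2=\mathsf A\iint\varphi(x)\varphi(y)\log\frac1{|x-y|}\,dx\,dy .$$
3. *For every test function, $\mathbb P(|\mathfrak h(\varphi)|>t)\le Ce^{-c_\varphi t^3}$. In particular $\mathfrak h(\varphi)$ is not Gaussian for any $\varphi\ne0$.*

**Corollary 1.2.** *As $|y|\to\infty$, we have $\mathbb E(u(y)-u(0))^2=(2\mathsf A+o(1))\log|y|$.*

Theorem 1.1 comes with a description of $\mathfrak h$. Let $x_1,x_2,\dots$ be i.i.d. points with a positive continuous density on $\mathbb R^3$. Take the branches from $x_1,\dots,x_n$ to infinity in the uniform spanning tree of $\delta\mathbb Z^3$. As $\delta=2^{-k}\to0$ they converge to a tree $\mathcal T_n\subset\mathbb R^3$ with $n-1$ branch points (Lemma 5.1).

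Two bounded subtrees meet at each branch point $v$. Name them $S_v^+$ and $S_v^-$ by tossing a fair coin, and keep this choice as $n$ grows. Let $\mu_n$ be the Brownian excursion measure in $\mathbb R^3\setminus\mathcal T_n$, normalised as in (5.1). For $f\in C_c^\infty(\mathbb R^3)$, put
$$M_n(f)=\frac12\sum_v\int_{e:\,S_v^+\to S_v^-}\big(f(\text{start of }e)-f(\text{end of }e)\big)\,\mu_n(de).\tag{1.1}$$

**Theorem 1.3.** *The variables $M_n(f)$ converge in $L^2$, and $\mathfrak h$ can be realised by*
$$\mathfrak h(-\nabla^2f)=\lim_{n\to\infty}M_n(f).$$
*There is a coupling of $u$ with the uniform spanning tree of $\mathbb Z^3$ in which the field and the branches converge jointly to $(\mathfrak h,(\mathcal T_n)_n)$ as $\delta=2^{-k}\to0$.*

### 1.2 Discussion of the results

**Comparison with imaginary geometry.** Berestycki, Laslier and Ray [5] showed that the winding of a planar uniform spanning tree converges to a Gaussian free field, and recovered that field from the continuum tree. Theorem 1.3 has the same form. A tree in $\mathbb Z^3$ has no winding, but it has a contour order once left and right are chosen at each vertex. Since (1.1) involves only the values of $f$ on $\mathcal T_n$, the approximating fields are harmonic off the revealed branches, as in the plane. We also follow [5] in passing to the limit on a truncated tree and estimating the remainder separately.

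**Relation to earlier results on pinned elastic media.** Logarithmic roughness in three dimensions was predicted by Nattermann [20] and by Giamarchi and Le Doussal [14], among others. It was observed numerically in [19]. Fedorenko, Le Doussal and Wiese [11] predicted non-Gaussian statistics by an expansion near four dimensions. They also proposed a link between loop-erased random walk and the *depinning* of periodic media [10], whereas our coupling concerns equilibrium.

Rigorous results exist for the planar model at high temperature [13], for linear random fields [7], and for disorder that is not periodic in the height [8]. We know of no published construction of a scaling limit in the present setting.

**Ingredients from elsewhere.** Voronoi cells of lattices attached to a graph are studied in [3]. Tilings of zonotopes by parallelepipeds go back to Shephard [24]; see also [1], and [15] for a computation of a total second moment. The orientation we use is Bernardi's [6], and its dissection property appears in Ding [9]. We include a direct proof.

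We also use Fomin's identity [12] and an argument of Lyons, Peres and Schramm [18]. Our results on three-dimensional loop-erased walk are taken from Kozma [16] and from Sapozhnikov and Shiraishi [22]. Convergence of finite subtrees is due to Angel, Croydon, Hernandez-Torres and Shiraishi [2].

### 1.3 A conjecture

We conjecture that $\mathfrak h$ is also the scaling limit of the random-phase sine-Gordon model on $\mathbb Z^3$ at every temperature and every nonzero coupling. We do not prove this: our coupling uses both zero temperature and the exact form of the pinning. We also expect the exponent $3$ in Theorem 1.1 to be sharp, but prove only the upper bound on the tails.

### 1.4 Overview of the proof

**Step 1.** The ground state is uniform in a convex polytope, which we tile by parallelepipeds indexed by spanning trees. This writes its Laplacian as the divergence of a flow read off a uniform spanning tree.

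**Step 2.** Fomin's identity turns the conditional mean given some branches into an integral over random walk excursions from these branches.

**Step 3.** We reveal the tree scale by scale. A branch at scale $r$ changes the conditional mean by order $r^2$, and a box of size $R$ needs about $(R/r)^3$ such branches. Scale $r$ thus contributes variance at most $CR^3r$, so small scales are negligible. The same estimates give the cubic tail.

**Step 4.** For finitely many branches, the excursion integral passes to the limit.

### 1.5 Organisation of the paper

Section 2 contains background. Steps 1 and 2 are in Section 3, Step 3 is in Section 4, and Step 4 is in Section 5. Section 6 completes the proofs. Constants $c,C>0$ may change from line to line, and are universal in Sections 2–4.

## 2. Background

**Notation.** We write $\Delta f(x)=\sum_{y\sim x}(f(x)-f(y))$ and $\langle f,g\rangle=\sum_xf(x)g(x)$. A *flow* $j$ is an antisymmetric function on oriented edges, and $\operatorname{div}j(x)=\sum_{y\sim x}j(x,y)$.

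In Sections 2–4, distances and diameters refer to the sup norm. For $s\in\{1,2,4,\dots\}$, an *$s$-cube* is a set $Q=sx+\{0,\dots,s-1\}^3$ with $x\in\mathbb Z^3$. We write $Q^k$ for the set of vertices within distance $ks$ of $Q$.

### 2.1 Random walk and excursions

Let $\operatorname{cap}K=\sum_{x\in K}P_x(\text{the walk never returns to }K)$. For an $s$-cube $Q$ we use two standard facts [17, Chapter 6].

* **(W1)** Let $K\subset Q^2$. A walk from any point of $Q$ hits $K$ before leaving $Q^4$ with probability at least $c\operatorname{cap}(K)/s$. A walk from a uniform point of $Q$ hits $K$ with probability at most $C\operatorname{cap}(K)/s$.
* **(W2)** If $K\subset Q$, then $\sum_{x\in K}P_x(\text{leave }Q^1\text{ before returning to }K)\le C\operatorname{cap}K\le Cs$.

Let $A\subset\mathbb Z^3$ be hit almost surely by random walk from every point. An *excursion* from $A$ is a path $e=(e_0,\dots,e_n)$, $n\ge1$, which lies in $A$ exactly at times $0$ and $n$. Give it mass $\mu_A(e)=6^{1-n}$. This measure is invariant under reversal. Its restriction to a given first step is the law of a walk stopped on $A$.

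Let $e^x$ be the excursion formed by two independent walks from $x\notin A$ stopped on $A$, the first one reversed. For $\Phi,g\ge0$,
$$\int\Phi(e)\sum_{0<i<n}g(e_i)\,\mu_A(de)=6\sum_{x\notin A}g(x)\,E\,\Phi(e^x).\tag{2.1}$$
We write $df(e)=f(e_0)-f(e_n)$, and set $\mu_\emptyset=0$.

**Lemma 2.1.** *(a) If $f$ has finite support, then $\int(df)^2\,d\mu_A\le2\mathcal E(f)$.*

*(b) If $Q$ is an $s$-cube and $\ell\ge16s$, then*
$$\mu_A(e\text{ meets }Q,\ \operatorname{diam}e\ge\ell)\le Cs\max_{x\in Q^2}P_x(\text{the walk stopped on }A\text{ reaches distance }\ell/4).$$

*Proof.* (a) Let $F$ be the harmonic extension of $f|_A$. By reversal,
$$\tfrac12\int(df)^2d\mu_A=\int f(e_0)\,df\,d\mu_A=\sum_{x\in A}f(x)\Delta F(x)=\mathcal E(F).$$
The Dirichlet principle gives $\mathcal E(F)\le\mathcal E(f)$.

(b) Such an excursion reaches distance $(\ell-s)/2$ from $Q$. By reversal, at the cost of a factor $2$, we may assume that it does so after visiting $Q$. Cut it at the last preceding visit $x\in Q$. The possible initial parts have total mass at most $6$. The final part leaves $Q^1$ before returning to $Q$, and then moves a further distance $\ell/4$. Sum over $x$ using (W2). ∎

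We also use Khasminskii's lemma in the following form. Suppose that a nondecreasing subadditive functional of a stopped walk has jumps at most $1$, and mean at most $C$ from every starting point. Then it has a uniform exponential tail. This follows by applying Markov's inequality and the strong Markov property at successive levels.

### 2.2 Uniform spanning tree and loop-erased walk

For finite $\Lambda$, let $T$ be the uniform spanning tree of the graph in which $\Lambda^c$ is contracted to a single vertex, the *root*. For $\Lambda=\mathbb Z^3$, let $T$ be the local limit of these trees. It is a one-ended tree [21], and we regard its root as lying at infinity.

The *branch* of a vertex is its path to the root. By Wilson's algorithm [4], branches can be sampled successively, as loop-erased walks stopped on the part already revealed. An infinite branch is hit almost surely by an independent walk [18].

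**Fomin's identity** [12]. Let $Y,Y'$ be independent walks started outside $A$ and stopped on $A$, with last edges $\beta,\beta'$. On the event that $Y'$ meets the loop-erasure of $Y$ outside $A$, the pairs $(\beta,\beta')$ and $(\beta',\beta)$ have the same law.

The next two results are used only in Section 5.

**Theorem 2.2** (Kozma [16, Theorem 6 and Section 6.1]). *Let $D\subset\mathbb R^3$ be a bounded open polyhedron, not necessarily convex, and let $x\in D$. Consider the loop-erasure of a walk on $\delta\mathbb Z^3$, started at a vertex nearest to $x$ and stopped on leaving $D$. It converges in law for the Hausdorff distance as $\delta=2^{-k}\to0$. A translation, rotation or dilation of $(D,x)$ acts in the same way on the limit law.*

**Theorem 2.3** (Sapozhnikov and Shiraishi [22, Theorems 3.1 and 6.1]). *Let $\gamma$ be the loop-erasure of an infinite walk from $0$ on $\delta\mathbb Z^3$. For every $\theta>0$ there is $\eta>0$ such that, for all small $\delta$, the following hold in the ball of radius $1/\theta$ with probability at least $1-\theta$.*

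*(a) From every vertex within distance $\eta$ of $\gamma$, an independent walk hits $\gamma$ before moving distance $\theta$, with probability at least $1-\theta$.*

*(b) Any two points of $\gamma$ within distance $\eta$ of each other are joined by a subpath of diameter at most $\theta$.*

The statements in [22] are quantitative and concern a walk stopped on leaving a ball. The form above follows by transience.

## 3. Ground states and spanning trees

### 3.1 The coupling

An oriented edge $(x,y)$ is called a *half-edge at $x$*. Enumerate the six half-edges at each vertex of $\Lambda$ in the same way. If $\Lambda$ is finite, enumerate the half-edges at the root arbitrarily. Let $(\varepsilon_v)$ be independent fair signs, independent of $T$. Order the half-edges at $v$ by the enumeration if $\varepsilon_v=1$, and by its reverse otherwise.

The *line* of a half-edge $b$ at $x$ consists of $b$ and, for each later vertex $v$ on the branch of $x$, the half-edge at $v$ through which the branch arrives. For two half-edges $b,b'$, their *merging vertex* is the first vertex $v$ common to the two branches. Let $a,a'$ be the half-edges at $v$ on the two lines, and put
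$$\mathsf s(b,b')=\begin{cases}1&\text{if }a\text{ precedes }a',\\-1&\text{if }a\text{ follows }a',\\0&\text{if }a=a'.\end{cases}$$
Thus $\mathsf s$ is antisymmetric, and $\mathsf s(b,b')$ is $\varepsilon_v$ times a function of $T$.

Let $U$ be a flow with independent values uniform on $[-\frac12,\frac12]$, independent of $T$ and the signs. Define
$$j(x,y)=\tfrac12\,\mathsf s\big((x,y),(y,x)\big)+U(x,y)\mathbf 1_{\{xy\in T\}},\qquad z=\operatorname{div}j .$$
The first term vanishes exactly on the edges of $T$.

**Proposition 3.1.** *If $\Lambda$ is finite, then $(\Delta u^\Lambda(x))_{x\in\Lambda}$ and $(z(x))_{x\in\Lambda}$ have the same law.*

*Proof.* We may fix the signs. The ground state is uniform in the Voronoi cell
$$\mathcal V=\{u\in\mathbb R^\Lambda:\mathcal E(u)\le\mathcal E(u+h)\text{ for all }h\in\mathbb Z^\Lambda\},$$
which has volume $1$. By the matrix-tree theorem, the volume of $\Delta\mathcal V$ is the number of spanning trees.

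For a spanning tree $T$, let $P_T\subset\mathbb R^\Lambda$ be the set of values of $z$ obtained with $|U|<\frac12$. It is a parallelepiped of volume $1$, because the reduced incidence matrix of a tree has determinant $\pm1$. If $\Delta u=\operatorname{div}j$ on $\Lambda$, $|j|\le\frac12$ and $h\in\mathbb Z^\Lambda$, then
$$\mathcal E(u+h)-\mathcal E(u)=\sum_{xy}\Big(2j(x,y)(h(x)-h(y))+(h(x)-h(y))^2\Big)\ge0 .$$
Hence $P_T\subset\Delta\mathcal V$. It remains to prove that the sets $P_T$ are disjoint.

Explore $T$ by depth-first search from the root, scanning the half-edges at each vertex in their order. List all edges $g_1,g_2,\dots$ in the order in which they are first met. Orient each one away from the vertex at which this happens. Then $j(g_i)=\frac12$ whenever $g_i\notin T$.

We claim that $j$ maximises $(j(g_1),j(g_2),\dots)$ lexicographically among flows bounded by $\frac12$ with the same divergence. Let $j'$ be another such flow and let $\vartheta=j'-j$. Let $g_k$ be the first edge with $\vartheta(g_k)\ne0$. If $g_k\notin T$, then $\vartheta(g_k)<0$.

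If $g_k\in T$, it points into a set $S$ consisting of a vertex and all its descendants. Every other edge leaving $S$ lies outside $T$. Such an edge was either met before $g_k$, so that $\vartheta$ vanishes on it, or is first met from inside $S$, so that its outward value of $\vartheta$ is at most $0$. Since $\vartheta$ has zero divergence, $\vartheta(g_k)$ is the sum of these outward values. So again $\vartheta(g_k)<0$, which proves the claim.

Now suppose that flows $j,j'$ belonging to trees $T\ne T'$ have the same divergence. The two lists agree up to and including the first edge $g_k$ that lies in only one tree. The claim, applied to both flows, gives $j(g_k)=j'(g_k)$. But one of these numbers is $\frac12$ and the other is smaller. ∎

### 3.2 The conditional mean

Let $\Lambda$ be finite or $\mathbb Z^3$. A *revealed set* $A$ consists of $\Lambda^c$ and finitely many branches, each started at a point chosen using only the earlier branches and independent randomness. Conditioning on $A$ includes its tree structure and the signs on it. This determines, for each excursion from $A$,
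$$\mathsf s(e)=\mathsf s\big((e_0,e_1),(e_n,e_{n-1})\big).$$
We set $\mathsf s(e)=0$ for one-step excursions in $\Lambda^c$.

**Lemma 3.2.** *If $f$ has finite support in $\Lambda$, then*
$$M(A):=\mathbb E\big[\langle z,f\rangle\mid A\big]=\frac14\int\mathsf s(e)\,df(e)\,\mu_A(de).$$

*Proof.* If $A=\emptyset$, both sides vanish. Otherwise, fix an edge $xy$. Let $b,b'$ be the half-edges at which the lines of $(x,y)$ and $(y,x)$ first reach $A$.

If the merging vertex of $(x,y)$ and $(y,x)$ lies outside $A$, then its sign is still unrevealed, and also $b=b'$. If it lies in $A$, then $\mathsf s((x,y),(y,x))=\mathsf s(b,b')$. Hence
$$J(x,y):=\mathbb E[j(x,y)\mid A]=\tfrac12\,\mathbb E[\mathsf s(b,b')\mid A].$$

For $x\notin A$, let $H_{xy}=H_x$ be the law of the half-edge through which a walk from $x$ enters $A$. For $x\in A$, let $H_{xy}$ be the point mass at $(x,y)$. We claim that
$$J(x,y)=\tfrac12\sum_{b,b'}H_{xy}(b)H_{yx}(b')\,\mathsf s(b,b').\tag{3.1}$$
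This is immediate if $x$ or $y$ lies in $A$. Otherwise run Wilson's algorithm from $x$ and then from $y$, and continue the second walk until it hits $A$. If it avoids the first loop-erasure outside $A$, the two walks enter $A$ through $b$ and $b'$. The complementary event contributes zero to $J$. It also contributes zero to the right side of (3.1), by Fomin's identity and the antisymmetry of $\mathsf s$.

For $x\notin A$ we have $\sum_{y\sim x}H_{yx}=6H_x$, so $\operatorname{div}J(x)=0$ by antisymmetry. For $x\in A$, (3.1) gives $\operatorname{div}J(x)=\frac12\int_{e_0=x}\mathsf s\,d\mu_A$. Thus $M(A)=\frac12\int\mathsf s(e)f(e_0)\,\mu_A(de)$. Reversing $e$ changes the sign of $\mathsf s(e)$, and the formula follows. ∎

## 4. Discrete estimates on uniform spanning trees

In this section $\Lambda$ is finite or $\mathbb Z^3$, all scales are powers of $2$, $R\ge2$, and $B=[-R,R]^3$. The function $f$ vanishes outside $\Lambda\cap B$ and changes by at most $1$ along each edge. So $df(e)=0$ unless $e$ has an endpoint in $B$, and
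$$|df(e)|\le C\min(\operatorname{diam}e,R).$$
We write $X=\langle z,f\rangle$.

**Theorem 4.1.** *For all $t\ge0$, we have $\mathbb P(|X|\ge tR^2)\le Ce^{-ct^3}$.*

Call a nonnegative variable $\xi$ *standard* if $\mathbb E[e^{c\xi}\mid A]\le C$, where $A$ is the set revealed so far. By Hölder's inequality, a combination of standard variables with summable weights is standard.

When a branch is added to $A$, we write $Y$ for the underlying walk, $\gamma$ for the set of new vertices, and $A'=A\cup\gamma$.

### 4.1 Adding one branch

Call an $r$-cube $Q$ *full* if $\operatorname{cap}(A\cap Q^1)\ge c_0r$. Call $A$ *$r$-dense* if all $r$-cubes meeting $4B$ are full. The constant $c_0$ is fixed by the next lemma, whose proof is the argument of [18].

**Lemma 4.2.** *If $c_0$ is small and $Q$ is not full, adding the branch from a uniform point of $Q$ makes it full with probability at least $c$.*

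*Proof.* Let $Y'$ be an independent copy of $Y$. Let $I$ count the pairs $(m,n)$ such that $Y_m=Y'_n$ and both walks have stayed in $Q^1\setminus A$ up to these times.

Without the constraint involving $A$, this count has mean at least $cr$ and second moment at most $Cr^2$. By (W1), each walk meets $A$ before leaving $Q^1$ with probability at most $Cc_0$. For small $c_0$, Cauchy–Schwarz therefore gives $\mathbb EI\ge cr$. Also $\mathbb EI^2\le Cr^2$.

For a counted pair, let $L$ be the loop-erasure of $Y[0,m]$. Let $i$ and $i'$ be the smallest indices of vertices of $L$ visited by $Y$ from time $m$ on, and by $Y'$ from time $n$ on. Given the two pasts, $i'\le i$ with probability at least $\frac12$, by symmetry. In that case $L_{i'}$ is never erased, so $Y'$ visits $\gamma\cap Q^1$.

The second moment method, applied to the number of such pairs, shows that $Y'$ visits $\gamma\cap Q^1$ with probability at least $c$. By (W1), $\mathbb E\operatorname{cap}(\gamma\cap Q^1)\ge cr$. This capacity is at most $Cr$, so it exceeds $c_1r$ with probability at least $c_1$. Here $c_1$ does not depend on $c_0$, and we take $c_0\le c_1$. ∎

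**Lemma 4.3.** *Add the branch from any vertex. For each scale $s$, both*
$$\mu_A(e\text{ meets }\gamma,\ s\le\operatorname{diam}e<2s)\quad\text{and}\quad\mu_{A'}(e\text{ joins }A\text{ to }\gamma,\ s\le\operatorname{diam}e<2s)$$
*are at most $s\xi_s$, with $\xi_s$ standard.*

*Proof.* Up to reversal, such an excursion starts in $A\cap Q^2$ for some $s$-cube $Q$ visited by $Y$ before it hits $A$. The excursion then reaches distance $s/2$ from its starting point.

For a given $Q$, the mass of these excursions is at most $C\operatorname{cap}(A\cap Q^2)$. For $s\ge8$ this follows from (W2) applied to cubes of side $s/8$, and for $s<8$ it is trivial. By (W1), this capacity is at most $Cs\,p_Q$, where
$$p_Q=\min_{x\in Q}P_x(\text{hit }A\text{ before leaving }Q^4).$$

By the strong Markov property, the mean of $\sum_{Q\text{ visited}}p_Q$ is at most the expected number of cubes $Q$ such that $Y$ ends in $Q^4$. This is at most $C$, from any starting point. Khasminskii's lemma concludes. ∎

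**Lemma 4.4.** *Suppose that $r=R$, or that $r<R$ and $A$ is $2r$-dense. Add the branch from any vertex. Then $|M(A')-M(A)|\le r^2\xi$, with $\xi$ standard.*

*Proof.* By (W1) and the Markov property, a walk started in $3B$ and stopped on $A$ satisfies
$$P(\text{it reaches distance }\ell)\le Ce^{-c\ell/r},\qquad\ell\le R.\tag{4.1}$$
For $r\ge R/16$ this is trivial from every starting point. Put $R'=\max(R,16r)$. Lemma 2.1(b) gives, for every $r$-cube $Q$ meeting $2B$,
$$\mu_A(e\text{ meets }Q,\ \operatorname{diam}e\ge\ell)\le Cre^{-c\ell/r},\qquad16r\le\ell\le R'.\tag{4.2}$$
Summing over cubes,
$$\mu_A(e\text{ meets }B,\ \operatorname{diam}e\ge R')\le Cr(R/r)^3e^{-cR/r}.\tag{4.3}$$
The same bounds hold for $A'$.

Let $N$ be the number of $r$-cubes meeting $2B$ that $Y$ visits, and let $\tau$ be the time $Y$ spends in $2B$. There are at most $C(R/r)^3$ such cubes in total, so (4.1) gives $\mathbb EN\le C$ from any starting point. Each visited cube contributes expected time at most $Cr^2$. By Khasminskii's lemma, $N$ and $\tau/r^2$ are standard.

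We now compare the two integrals given by Lemma 3.2. Excursions from $A$ that avoid $\gamma$ contribute equally to both. An excursion from $A$ that meets $\gamma$ has a first piece from $A$ to $\gamma$ and a last piece from $\gamma$ to $A$. The images of $\mu_A$ under these two maps are the corresponding restrictions of $\mu_{A'}$. Therefore
$$|M(A')-M(A)|\le C\int_{e\text{ meets }\gamma\text{ and }B}\min(\operatorname{diam}e,R)\,\mu_A(de)+\Big|\int_{e:\,\gamma\to\gamma}\mathsf s\,df\,d\mu_{A'}\Big|.\tag{4.4}$$
The first integral splits into three parts:

* Diameters below $16r$ contribute at most $C\sum_{s\le8r}s^2\xi_s$, by Lemma 4.3.
* Excursions with diameter in $[16r,R)$ meet one of the $N$ cubes. They contribute at most $Cr^2N$, by (4.2).
* The remaining excursions contribute at most $Cr^2$, by (4.3).

In the second integral, the merging vertex is an endpoint of the excursion. So this integral equals $\sum_{v\in\gamma}\varepsilon_vc_v$, where the signs are independent of $A$ and $\gamma$. Excursions from $v$ have total mass $6$, so
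$$c_v^2\le C\int_{e_0=v}(df)^2\,d\mu_{A'}.\tag{4.5}$$

If $r\ge R/16$, Lemma 2.1(a) gives $\sum c_v^2\le CR^3\le Cr^4$. Otherwise each $v\in2B$ has $c_v^2\le Cr^2$ by (4.1), and the other vertices together contribute at most $Cr^3$ by (4.3). In both cases $\sum c_v^2\le Cr^2(\tau+r^2)$. Hoeffding's inequality and the exponential tail of $\tau/r^2$ show that the last term of (4.4) is $r^2$ times a standard variable. ∎

### 4.2 Revealing the tree

*Stage $r$* treats the $r$-cubes meeting $4B$ one at a time. While the current cube is not full, it adds the branch from a fresh uniform point of that cube. We run the stages in decreasing order of $r$. After stage $1$ we add the branches from all remaining vertices of $2B$. None of these choices uses the signs.

By Lemma 4.2, the number of branches used for one cube has a geometric tail. A sum of successive standard variables over these branches is therefore standard. Indeed, for it to exceed $x$, either more than $cx$ branches are used, or the first $cx$ terms already exceed $x$. Both events have exponentially small probability if $c$ is small.

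**Proposition 4.5.** *If $A$ is $\rho$-dense, with $2\le\rho\le R$, then*
$$\mathbb E\big[e^{\lambda(X-M(A))}\mid A\big]\le e^{C\lambda^2R^3\rho}\qquad\text{for }|\lambda|\le c/\rho^2 .$$
*In particular $\operatorname{Var}(X\mid A)\le CR^3\rho$.*

*Proof.* Run the stages $r<\rho$. The variable $X$ is bounded, so the change $D$ in $M$ while one $r$-cube is treated has conditional mean zero. By Lemma 4.4, $|D|/r^2$ is standard. Hence the conditional mean of $e^{\lambda D}$ is at most $e^{C\lambda^2r^4}$ for $|\lambda|\le c/r^2$.

Stage $r$ has at most $C(R/r)^3$ cubes, and $\sum_{r<\rho}(R/r)^3r^4\le CR^3\rho$. The final branches obey the same estimate with $r=1$. Once they are revealed, $X-M$ is a sum of at most $CR^3$ independent bounded centred terms coming from $U$. ∎

For the large scales we use a direct bound. Call an excursion *ancestral* if its merging vertex is one of its endpoints and is not the root. Let $M^{\rm anc}(A)$ be the contribution of ancestral excursions to $M(A)$.

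**Lemma 4.6.** *Let $A$ be obtained by adding branches $\gamma_1,\dots,\gamma_m$ to $\Lambda^c$, and let $\rho\le R$.*

*(a) $M^{\rm anc}(A)=\sum_v\varepsilon_vc_v$, where the $c_v$ do not depend on the signs and $\sum c_v^2\le CR^3$.*

*(b) $\int_{\operatorname{diam}e\ge\rho}|df|\,d\mu_A\le CR^3/\rho$.*

*(c) The integral of $|df|$ over non-ancestral excursions of diameter less than $\rho$ is at most $\rho^2\sum_{k\le m}\xi^{(k)}$, where $\xi^{(k)}$ is standard given the earlier branches.*

*Proof.* (a) Argue as for (4.5) and apply Lemma 2.1(a).

(b) The excursions with an endpoint in $B$ and diameter at least $\rho$ have mass at most $CR^3/\rho^2$. For $\rho\ge16$ this is Lemma 2.1(b) with $s=\rho/16$, and otherwise it is trivial. Now use Cauchy–Schwarz and Lemma 2.1(a).

(c) An excursion with both endpoints in the same $\gamma_k$ is ancestral. So a non-ancestral excursion with $df\ne0$ joins some $\gamma_k$ to the set revealed before $\gamma_k$. It was already an excursion, with the same mass, just after $\gamma_k$ was added. Apply Lemma 4.3 and sum over $s<\rho$. ∎

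*Proof of Theorem 4.1.* Since $|X|\le CR^3$, it suffices to bound $\mathbb P(|X|\ge CtR^2)$ when $t\in[1,R/2]$ is a power of $2$. Put $\rho=R/t$, and let $A$ be the set revealed by the stages $R,R/2,\dots,\rho$. It is $\rho$-dense.

Proposition 4.5 with $\lambda=\pm c/\rho^2$ gives
$$\mathbb P\big(|X-M(A)|\ge CR^3/\rho\big)\le2e^{-(R/\rho)^3},$$
and $R^3/\rho=tR^2$. It remains to bound the three parts of $M(A)$ in Lemma 4.6.

Part (b) is at most $CtR^2$. By Hoeffding's inequality, part (a) exceeds $tR^2$ in absolute value with probability at most $2e^{-ct^2R}\le2e^{-ct^3}$. For part (c), at most $Ct^3$ cubes have been treated. Grouping the variables $\xi^{(k)}$ by cube shows that their sum is at most $Ct^3$ with probability at least $1-e^{-t^3}$. Since $\rho^2t^3=tR^2$, the theorem follows. ∎

## 5. Convergence of the tree field

In this section $\Lambda=\mathbb Z^3$ and $\delta=2^{-k}$. Paths are rescaled by $\delta$ in space and $\delta^2/3$ in time. For $f\in C_c^\infty(\mathbb R^3)$, put
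$$X^\delta(f)=\delta\,\langle z,f(\delta\,\cdot)\rangle .$$

### 5.1 Finitely many branches

Fix distinct points $x_1,\dots,x_n$. Let $\gamma^\delta_1,\dots,\gamma_n^\delta$ be the successive paths of Wilson's algorithm from their nearest vertices, and let $\mathcal T_n^\delta$ be their union. The next lemma is essentially contained in [2]. We give the argument because we also need invariance and convergence of hitting times.

**Lemma 5.1.** *These paths converge jointly in law, as curves up to reparametrisation in $\mathbb R^3\cup\{\infty\}$. The limit $\mathcal T_n$ is an embedded tree with leaves $x_1,\dots,x_n,\infty$ and $n-1$ branch points of degree three. Its law is covariant under translations, rotations and dilations.*

*Couple the trees so that they converge almost surely, and couple an independent walk so that it converges to a Brownian motion. Then the walk stopped on $\mathcal T^\delta_n$ converges in probability to the Brownian motion stopped on $\mathcal T_n$.*

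*Proof.* Each full branch from $x_i$ to infinity is an infinite loop-erased walk, so Theorem 2.3 applies to it. Part (b) and transience make the curves tight. They also show that every limit is a simple curve, which is determined by its trace and starting point.

Consider a subsequential limit. By Theorem 2.3(a), applied at a large scale, the discrete hitting times are tight. Their lower limit is at least the Brownian hitting time, because $\mathcal T_n$ is closed. Conversely, once the walk is close to $\mathcal T_n^\delta$, part (a) forces it to hit before moving appreciably. This proves the assertion on stopped walks.

Part (a) also shows that the limit of $\gamma_i^\delta$ meets $\mathcal T_{i-1}$ only at its endpoint. Points are polar for Brownian motion. So the starting points lie off the earlier curves, and each endpoint avoids the starting points and the earlier branch points.

We identify the law by induction. For $\gamma^\delta_1$, stop the walk on leaving a large cube, and use transience and Theorem 2.2.

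For $i\ge2$, take a large cube and remove all closed cubes of a grid of mesh $\eta$ that come within distance $\eta$ of $\mathcal T_{i-1}$. Let $D$ be the component containing $x_i$. Choose $\theta\gg\eta_1\gg\eta$. By Theorem 2.3(a), the following hold with high probability:

* after first coming within distance $\eta_1$ of the tree, the walk moves less than $\theta$ before hitting it;
* after leaving $D$, the walk stays within distance $\eta_1$ of the tree until it hits it.

On these events the loop-erasure at the exit from $D$ and the path $\gamma_i^\delta$ differ only by terminal arcs of diameter at most $2\theta$.

So the conditional law of the limit of $\gamma^\delta_i$ is the limit of the laws in Theorem 2.2, as $D$ exhausts the complement of $\mathcal T_{i-1}$. This determines it. The argument works equally with translated, rotated or dilated grids, which gives covariance. ∎

Given a limit tree, let $e^x$ be the path formed by two independent Brownian motions from $x$ stopped on $\mathcal T_n$, the first one reversed. The Brownian excursion measure is characterised by
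$$\int\Phi(e)\,\ell_g(e)\,\mu_n(de)=2\int g(x)\,E\,\Phi(e^x)\,dx,\qquad\ell_g(e)=\int g(e_t)\,dt.\tag{5.1}$$
This is the continuum form of (2.1) for the measure $\delta\mu_{\mathcal T_n^\delta}$. Under a dilation by $\lambda$, the measure is multiplied by $\lambda$.

**Proposition 5.2.** *Let $M_n^\delta(f)=\mathbb E[X^\delta(f)\mid\mathcal T_n^\delta]$. Then $M^\delta_n(f)$ converges in law, jointly with the tree, to $M_n(f)$. The integrals in (1.1) converge absolutely.*

*Proof.* At each branch point, the order of the two subtrees is a fair coin toss independent of the tree. Couple the trees and these coins so that they converge almost surely.

We use Lemma 3.2, and Lemma 4.6 with $R\asymp1/\delta$. The function $\delta f(\delta\,\cdot)$ changes by $O(\delta^2)$ along each edge. So the ancestral excursions contribute a term of variance $O(\delta)$. For non-ancestral excursions of rescaled diameter less than $2\eta$, the integral of the absolute value has mean $O(n\eta^2)$.

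It therefore suffices to treat the non-ancestral excursions, with a continuous cutoff that vanishes for diameters below $\eta$ and equals $1$ above $2\eta$. Call the resulting integrand $\Phi$. It is bounded, and vanishes unless an endpoint lies in $\operatorname{supp}f$.

Choose a continuous compactly supported $g\ge0$ equal to $1$ on a unit neighbourhood of $\operatorname{supp}f$. By Lemma 2.1(b), the excursions from $\operatorname{supp}f$ that reach distance $\eta/4$ have $\delta\mu$-mass at most $C_{\eta,f}$. Those with $\Phi\ne0$ must then move a further distance comparable to $\eta$. By the Markov property, the part of the integral with $\ell_g\le\theta$ is therefore uniformly small as $\theta\to0$. We remove it with a second continuous cutoff.

By (2.1), what remains is
$$2\delta^3\sum_{x\in\delta\mathbb Z^3\setminus\mathcal T_n^\delta}g(x)\,E\big[\Phi(e^x)/\ell_g(e^x)\big],$$
and the integrand is bounded. For almost every $x$ the two stopped walks converge, by Lemma 5.1. The Brownian hitting points avoid the branch points. So the discrete endpoints lie on the corresponding arcs of the discrete tree, with probability tending to one.

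The excursion is non-ancestral exactly when these arcs lie in the two different subtrees at some branch point. Its sign is then given by the coin at that point. Dominated convergence and (5.1) now give the result. Absolute convergence follows from the same bounds and Fatou's lemma. ∎

### 5.2 The limit field

**Proposition 5.3.** *Let the points $x_i$ be as in Theorem 1.3. Then $M_n(f)$ converges in $L^2$ to a limit $X(f)$. The variables $X^\delta(f)$ converge to $X(f)$ in law and in moments, jointly in $f$ and jointly with the trees.*

*The law of $X$ is invariant under translations, rotations and the maps $f\mapsto\lambda^{-1}f(\cdot/\lambda)$. It is not identically zero.*

*Proof.* Take $R\asymp1/\delta$ such that $B$ contains the support of $f(\delta\,\cdot)$. Let $\rho=\eta/\delta$, with $\eta$ a small power of $2$. There are boundedly many $\rho$-cubes meeting $4B$, and on each of them the law of $x_i$ dominates a fixed multiple of the uniform law. By Lemma 4.2, the probability that $\mathcal T^\delta_n$ is $\rho$-dense tends to one as $n\to\infty$, uniformly in small $\delta$.

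On this event, Proposition 4.5 bounds the conditional variance of $X^\delta(f)$ by $C_f\eta$. On its complement we use the uniform fourth moment bound from Theorem 4.1. Hence
$$\lim_{n\to\infty}\limsup_{\delta\to0}\mathbb E\big(X^\delta(f)-M_n^\delta(f)\big)^2=0.\tag{5.2}$$
Together with Proposition 5.2 and Theorem 4.1, this gives the convergence statements.

The law of $X$ is the limit of the laws of $X^\delta$, so it does not depend on the density of the points. Invariance therefore follows from Lemma 5.1, formula (1.1) and the scaling of $\mu_n$.

Finally, fix $x_1\ne x_2$. Let $f\ge0$ be positive at $x_2$ and supported in a ball so small that the first branch avoids it with positive probability. On that event, $2|M_2(f)|$ is the integral of $f(\text{start})$ over excursions from the arc containing $x_2$ to the arc containing $x_1$.

This integral is positive. Indeed, by Theorem 2.3(a) and Lemma 5.1, Brownian motion started close enough to $x_i$ first hits $\mathcal T_2$ near $x_i$ with positive probability. An embedded tree does not separate $\mathbb R^3$, so these harmonic functions are positive everywhere off the tree. Positivity now follows from (5.1). Thus
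$$\mathbb EX(f)^2\ge\liminf_{\delta\to0}\mathbb EM_2^\delta(f)^2\ge\mathbb EM_2(f)^2>0 .\qquad∎$$

**Lemma 5.4.** *If $\delta\to0$ and $|y|\to\infty$ with $y\in\delta\mathbb Z^3$, then $\mathbb E\big[X^\delta(f)X^\delta(f(\cdot-y))\big]\to0$.*

*Proof.* By (5.2) we may replace the two variables by their conditional means given two groups of $n$ branches. The second group starts from independent points translated by $y$.

Sample the first group first. It lies in the range of $n$ walks, so it avoids the ball of radius $|y|^{1/2}$ about $y$ with probability tending to one.

In any fixed ball about $y$, the second group can then be coupled with high probability to an independent copy. For its first branch this follows from transience. For the later branches it follows from tightness of their hitting times.

So the two trees and their coins converge to independent copies. By Proposition 5.2 and uniform integrability, the covariance tends to zero. ∎

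## 6. Proof of the main results

### 6.1 The infinite-volume ground state

Let $G=\Delta^{-1}$ on $\mathbb Z^3$, and let $\chi$ be a smooth cutoff equal to $1$ near $0$. For finitely supported $\psi$ with sum zero, define
$$\langle u,\psi\rangle=\lim_{R\to\infty}\langle z,\chi(\cdot/R)\,G\psi\rangle,\qquad u(0)=0.\tag{6.1}$$

**Proposition 6.1.** *The limit (6.1) exists in $L^2$. The field $u$ has stationary increments and satisfies $\Delta u=z$. For $\Lambda=[-L,L]^3$, the finite-dimensional laws of $u^\Lambda-u^\Lambda(0)$ converge to those of $u$.*

*Proof.* Let $F$ be $G\psi$ or $G_\Lambda\psi$, where $G_\Lambda$ is the Dirichlet Green function. Uniformly in large $L$,
$$|F(x)|\le C_\psi(1+|x|)^{-2},\qquad|\nabla F(x)|\le C_\psi(1+|x|)^{-3}.$$
These are the gradient estimates for harmonic functions, applied near $\partial\Lambda$ after odd reflection.

Use a smooth partition of unity to split $F$ into pieces $F_R$ supported on dyadic annuli of size $R$. Theorem 4.1 gives $\|\langle z,F_R\rangle\|_{L^2}\le C_\psi/R$, in both finite and infinite volume. So (6.1) converges, and the limit does not depend on the centre of the cutoff. Stationarity follows, as does $\Delta u=z$.

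The value of $j$ on an edge depends only on $U$, the signs, and two branches up to their merging vertex. By Wilson's algorithm, $j$ converges locally in law as $L\to\infty$. Since $G_\Lambda\to G$ pointwise, Proposition 3.1 gives the last assertion. ∎

The field $z$ is bounded, centred and stationary. Let $\sigma_z$ be its spectral measure on $[-\pi,\pi]^3$. On $k\ne0$ set
$$\sigma(dk)=\Big(\sum_i2(1-\cos k_i)\Big)^{-2}\sigma_z(dk).$$
For $f\in C_c^\infty(\mathbb R^3)$, Theorem 4.1 gives $\operatorname{Var}\langle z,f(\cdot/R)\rangle\le C_fR^2$. Choose $f$ with $\hat f\neq0$ on $\{|k|\le2\}$. Then this bound shows that $\sigma_z(\{0\})=0$ and that
$$\sigma\{a\le|k|\le2a\}\le C\qquad\text{for all }a>0 .\tag{6.2}$$
By (6.1),
$$\mathbb E\langle u,\psi\rangle^2=\int|\hat\psi|^2\,d\sigma .\tag{6.3}$$

### 6.2 Proof of Theorems 1.1 and 1.3

**Arbitrary meshes.** Write $\delta=\theta2^{-k}$ with $\theta\in[1,2]$. Then $X^\delta(f)=\theta X^{2^{-k}}(f(\theta\,\cdot))$. By Theorem 4.1, the right side is continuous in $\theta$ in $L^2$, uniformly in $k$. For fixed $\theta$ it converges to $\theta X(f(\theta\,\cdot))$, which has the law of $X(f)$, jointly in $f$. Hence $X^\delta$ converges in law to $X$ along all $\delta\to0$.

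**Test functions.** Given a test function $\varphi$, let $f$ be the decaying solution of $-\nabla^2f=\varphi$, and put $f_K=\chi(\cdot/K)f$.

The difference $\int u^\delta\varphi-X^\delta(f_K)$ has the form $\langle u,\psi^\delta\rangle$. Let $\psi_K=\varphi+\nabla^2f_K$. The functions $\hat\psi^\delta(\delta k)$ converge locally uniformly to $\hat\psi_K(k)$. They are bounded by $C_K\min(|k|,|k|^{-1})$ on $\delta^{-1}[-\pi,\pi]^3$.

For large $K$, the function $\psi_K$ has integral zero, is supported where $|x|\asymp K$, and satisfies $|\psi_K|+K|\nabla\psi_K|\le C_\varphi K^{-4}$. Therefore
$$|\hat\psi_K(k)|\le C_\varphi K^{-1}\min\big(K|k|,(K|k|)^{-1}\big).$$
By (6.2) and (6.3),
$$\limsup_{\delta\to0}\mathbb E\Big(\int u^\delta\varphi-X^\delta(f_K)\Big)^2\le C_\varphi K^{-2}.$$
So the finite-dimensional laws of $u^\delta$ converge to those of $\mathfrak h(\varphi):=\lim_KX(f_K)$. Along dyadic meshes the convergence is joint with the trees.

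**Tightness.** By (6.2) and (6.3), the expected squared $H^{-\eta}$ norm of $u^\delta$ on a fixed ball, modulo constants, is at most
$$C\sum_{m\in\mathbb Z}\min(2^{2m},2^{-2\eta m})<\infty .$$
This holds for every $\eta>0$, so the compact Sobolev embedding gives tightness. Together with Proposition 5.3, this proves the convergence in Theorem 1.1, its first assertion, and Theorem 1.3.

**Covariance.** Let $\sigma^\delta$ be the image of $\sigma$ under $k\mapsto k/\delta$. By (6.2), these measures have vague subsequential limits $\sigma^0$ on $\mathbb R^3\setminus\{0\}$, and each limit satisfies
$$\mathbb EX(f)^2=\int|k|^4|\hat f(k)|^2\,\sigma^0(dk).$$
This determines $\sigma^0$. By Proposition 5.3, it is nonzero and invariant under rotations and dilations. Hence
$$\sigma^\delta\to\frac{\mathsf A}{4\pi}\,|k|^{-3}dk\qquad\text{for some }\mathsf A\in(0,\infty).\tag{6.4}$$
This is the Fourier form of the second assertion.

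**Tails.** If $f$ is supported in a ball of radius $R$, Theorem 4.1 gives in the limit
$$\mathbb P\big(|X(f)|>tR^2\|\nabla f\|_\infty\big)\le Ce^{-ct^3}.$$
Split the decaying solution of $-\nabla^2f=\varphi$ into dyadic pieces $f_R$, $R\ge1$. They satisfy $\|\nabla f_R\|_\infty\le C_\varphi R^{-3}$. So $X(f_R)$ has norm at most $C_\varphi/R$ in the Orlicz space associated with $e^{|x|^3}-1$. These norms are summable, which proves the tail bound for $\mathfrak h(\varphi)$.

If $\varphi\ne0$, then $\mathfrak h(\varphi)$ has positive variance by (6.4). With this tail it cannot be Gaussian. ∎

### 6.3 Proof of Corollary 1.2

By (6.3),
$$\mathbb E(u(y)-u(0))^2=2\int(1-\cos k\cdot y)\,\sigma(dk).$$
Choose a smooth radial function $\zeta$, supported in an annulus, with $\sum_{m\in\mathbb Z}\zeta(2^mk)^2=1$ for $k\neq0$. Insert this partition of unity. By (6.2), the terms with $m<0$ or $2^m>|y|$ sum to $O(1)$, and each other term is bounded.

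By (6.4), $\int\zeta(2^mk)^2\sigma(dk)\to\mathsf A\log2$ as $m\to\infty$. Moreover,
$$\int\cos(k\cdot y)\,\zeta(2^mk)^2\,\sigma(dk)\to0\qquad\text{when }m\to\infty\text{ and }2^{-m}|y|\to\infty .$$
To see this, apply Lemma 5.4 to compactly supported approximations of the Schwartz function with Fourier transform $\zeta(k)/|k|^2$, and control the approximation error by (6.2).

There are $\log_2|y|+O(1)$ relevant values of $m$. Summing over them gives $(2\mathsf A+o(1))\log|y|$. ∎

## References

[1] Y. An, M. Baker, G. Kuperberg and F. Shokrieh. Canonical representatives for divisor classes on tropical curves and the Matrix-Tree Theorem. *Forum Math. Sigma* 2, 2014.

[2] O. Angel, D. Croydon, S. Hernandez-Torres and D. Shiraishi. Scaling limits of the three-dimensional uniform spanning tree and associated random walk. *Ann. Probab.* 49, 2021.

[3] R. Bacher, P. de la Harpe and T. Nagnibeda. The lattice of integral flows and the lattice of integral cuts on a finite graph. *Bull. Soc. Math. France* 125, 1997.

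[4] I. Benjamini, R. Lyons, Y. Peres and O. Schramm. Uniform spanning forests. *Ann. Probab.* 29, 2001.

[5] N. Berestycki, B. Laslier and G. Ray. Dimers and imaginary geometry. *Ann. Probab.* 48, 2020.

[6] O. Bernardi. Tutte polynomial, subgraphs, orientations and sandpile model: new connections via embeddings. *Electron. J. Combin.* 15, 2008.

[7] P. Dario, M. Harel and R. Peled. Random-field random surfaces. *Probab. Theory Related Fields* 186, 2023.

[8] B. Dembin, D. Elboim, D. Hadas and R. Peled. Minimal surfaces in random environment. arXiv:2401.06768.

[9] C. Ding. A framework unifying some bijections for graphs and its connection to Lawrence polytopes. arXiv:2306.07376.

[10] A. Fedorenko, P. Le Doussal and K. Wiese. Field theory conjecture for loop-erased random walks. *J. Stat. Phys.* 133, 2008.

[11] A. Fedorenko, P. Le Doussal and K. Wiese. Non-Gaussian effects and multifractality in the Bragg glass. *EPL* 105, 2014.

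[12] S. Fomin. Loop-erased walks and total positivity. *Trans. Amer. Math. Soc.* 353, 2001.

[13] C. Garban and A. Sepúlveda. Statistical reconstruction of the Gaussian free field and KT transition. arXiv:2002.12284.

[14] T. Giamarchi and P. Le Doussal. Elastic theory of flux lattices in the presence of weak disorder. *Phys. Rev. B* 52, 1995.

[15] R. de Jong and F. Shokrieh. Tropical moments of tropical Jacobians. arXiv:1810.02639.

[16] G. Kozma. The scaling limit of loop-erased random walk in three dimensions. *Acta Math.* 199, 2007.

[17] G. Lawler and V. Limic. *Random Walk: A Modern Introduction.* Cambridge University Press, 2010.

[18] R. Lyons, Y. Peres and O. Schramm. Markov chain intersections and the loop-erased walk. *Ann. Inst. H. Poincaré Probab. Statist.* 39, 2003.

[19] D. McNamara, A. Middleton and C. Zeng. Simulation of the zero-temperature behavior of a three-dimensional elastic medium. *Phys. Rev. B* 60, 1999.

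[20] T. Nattermann. Scaling approach to pinning: charge density waves and giant flux creep in superconductors. *Phys. Rev. Lett.* 64, 1990.

[21] R. Pemantle. Choosing a spanning tree for the integer lattice uniformly. *Ann. Probab.* 19, 1991.

[22] A. Sapozhnikov and D. Shiraishi. On Brownian motion, simple paths, and loops. *Probab. Theory Related Fields* 172, 2018.

[24] G. Shephard. Combinatorial properties of associated zonotopes. *Canad. J. Math.* 26, 1974.
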